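\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ds}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hc}{\mathcal{H}^{n-1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Om}{\Omega}

\begin{document}

\title[Arbitrarily moving domains]{$L^p$ and BMO Solvability for the Heat Equation in Arbitrarily Moving Domains}
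\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K05, 35K20, 42B37, 28A75}
\keywords{Dirichlet problem, caloric measure, time-varying domains, Carleson measures, BMO}

\begin{abstract}
Let $\Om\subset\ree$ be an open set whose time slices have Ahlfors-David regular boundaries and two-sided corkscrews, with uniform constants. Nothing is assumed about how the slices depend on time. We prove that the $L^p$ Dirichlet problem for the heat equation is solvable for some finite $p$ if and only if two conditions hold: $\Om$ grows at most at a Lip(1/2) rate, and the oscillation in time of its indicator function satisfies a square Carleson condition. In particular, every shrinking family of such slices is admissible, and no backwards in time thickness is needed. For unbounded slices, we show that this thickness is exactly what separates BMO solvability from $L^p$ solvability.
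\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}\label{s1}

For Laplace's equation, solvability of the Dirichlet problem with $L^p$ data is now understood in geometric terms. It holds for some $p<\infty$ in Lipschitz domains \cite{Da}, and more generally in open sets with Ahlfors-David regular (ADR) boundary and two-sided corkscrews \cite{DJ,BL}. A necessary and sufficient condition is given in \cite{AHMMT}. The endpoint case of BMO data is treated in \cite{DKP,HLe}.

For the heat equation one must also decide how the domain may move. Kaufman and Wu \cite{KW} showed that a Lip(1,1/2) graph can move too roughly. Lewis and Murray \cite{LM} proved that half a time derivative in BMO is sufficient, and Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN1} proved that, among Lip(1,1/2) graphs, it is necessary. Beyond graphs, the corresponding notion is parabolic uniform rectifiability \cite{HLN1,HLN2}; see \cite{BHHLN} for sufficient conditions and \cite{BHMN2,BHHW} for necessity. Without any connectivity hypothesis, Genschaw and Hofmann showed that $L^p$ solvability is equivalent to the weak-$A_\infty$ property of caloric measure \cite{GH1}, and that it follows from BMO solvability \cite{GH2}; see also \cite{DPP}.

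Each of these results starts from a hypothesis on the motion. Either the boundary is Lip(1/2) in time, or it is parabolic ADR and has some thickness backwards in time. Such hypotheses exclude a wall that jumps, or a piece of the domain that suddenly disappears.

The purpose of this paper is to determine exactly which motions are admissible when nothing is assumed about the motion in advance. Our only hypothesis concerns each time slice $\Om_t:=\{X:(X,t)\in\Om\}$ separately.

\begin{definition}[\textbf{Regular slices}]\label{dslices}
Let $n\ge2$, $\Lambda\ge2$ and $0<R_0\le\infty$. An open set $\Om\subset\ree$ has \emph{regular slices} if each $\Om_t$ is a nonempty proper subset of $\re^n$ of diameter at most $\Lambda R_0$, and if, for all $x\in\partial\Om_t$ and $r>0$,
\begin{enumerate}
\item $\Hc(\partial\Om_t\cap B(x,r))\le\Lambda r^{n-1}$;
\item $B(x,r)\setminus\Om_t$ contains a ball of radius $r/\Lambda$;
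\item $B(x,r)\cap\Om_t$ contains a ball of radius $r/\Lambda$, provided that $r<R_0$.
\end{enumerate}
\end{definition}

For example, the slices may be chord-arc domains of comparable size, or regions above uniformly Lipschitz graphs. They need not be connected, and their topology may change with $t$.

A few more definitions are needed to state the results. Put $\|(X,t)\|:=\max(|X|,|t|^{1/2})$, and let $Q_r(X,t):=B(X,r)\times(t-r^2,t+r^2)$ be the corresponding ball, which we call a cylinder. Set
\[
\ds(X,t):=\dist(X,\re^n\setminus\Om_t),\qquad \Sigma:=\{(x,t):x\in\partial\Om_t\},\qquad d\sigma:=d\Hc|_{\partial\Om_t}\,dt .
\]
Let $\omega^{\bX}$ be caloric measure for $\partial_t-\Delta$. For $f\in C_c(\ree)$, let $v(\bX)=\int f\,d\omega^{\bX}$ be the Perron solution, and put
\[
Nv(\bx):=\sup\{|v(\bY)|:\ \|\bY-\bx\|<2\ds(\bY)\}.
\]
We measure the motion in a cylinder $B\times T$ by the average fraction of $B$ that changes sides:
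\[
\gamma(B\times T):=\fint_T\fint_T\frac{|(\Om_t\triangle\Om_s)\cap B|}{|B|}\,ds\,dt .
\]

Our main result is the following characterization.

\begin{theorem}\label{tmain}
Let $\Om$ have regular slices. The following are equivalent.
\begin{enumerate}
\item[(a)] For some $p\in(1,\infty)$, $\|Nv\|_{L^p(\sigma)}\le C\|f\|_{L^p(\sigma)}$ for all $f\in C_c(\ree)$.
\item[(b)] For some $p\in(1,\infty)$ and every $\bX\in\Om$, we have $\omega^{\bX}\ll\sigma$ and
\[
\|d\omega^{\bX}/d\sigma\|_{L^{p'}(\sigma)}\le C\,\ds(\bX)^{-(n+1)/p}.
\]
\item[(c)] There is $M\ge1$ such that
\begin{equation}\label{growth}
\ds(X,t)\le\ds(X,s)+M\sqrt{t-s}\qquad(X\in\re^n,\ s<t),
\end{equation}
and, for every cylinder $Q_R$ with $R<R_0$,
\begin{equation}\label{carl}
\int_0^R\iint_{Q_R}\gamma\big(Q_r(\bX)\big)^2\,d\bX\,\frac{dr}{r^2}\le MR^{n+1}.
\end{equation}
\end{enumerate}
The constants in each statement depend only on $n$, $\Lambda$ and the constants in any other.
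\end{theorem}

Condition \eqref{growth} is one-sided. It makes the complement of $\Om$ thick \emph{forwards} in time, which is the opposite direction from the one assumed in \cite{GH1,GH2}. The role of backwards thickness is explained by our second theorem. Put
\[
\|f\|_*:=\sup_{\bX,\,r}\ \inf_{c\in\re}\ r^{-n-1}\int_{Q_r(\bX)}|f-c|\,d\sigma .
\]
We say that the Dirichlet problem is \emph{BMO-solvable} if, for all $f\in C_c(\ree)$,
\begin{equation}\label{bmo}
\sup_{\bx\in\partial\Om,\ r>0}\ r^{-n-1}\iint_{\Om\cap Q_r(\bx)}|\nabla v(\bY)|^2\,\ds(\bY)\,d\bY\le C\|f\|_*^2 .
\end{equation}
This is the estimate studied in \cite{GH2}, normalized so that it makes sense when $\sigma$ is not ADR.

\begin{theorem}\label{tbmo}
Let $\Om$ have regular slices, with $R_0=\infty$. The Dirichlet problem is BMO-solvable if and only if the conditions of Theorem \ref{tmain} hold and, for some $M$,
\begin{equation}\label{back}
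\ds(x,s)\le M\sqrt{t-s}\qquad\big((x,t)\in\Sigma,\ s<t\big).
\end{equation}
\end{theorem}

\begin{remark}
Suppose that $\Om_t\subset\Om_s$ whenever $s<t$. Then \eqref{growth} is trivial. Each line parallel to the time axis changes sides at most once, so $\iint_{Q_R}\gamma(Q_r(\bX))\,d\bX\lesssim r^2R^n$, and \eqref{carl} follows. Thus \emph{the $L^p$ Dirichlet problem is solvable in every shrinking open set with regular slices}, however discontinuous the motion, with $p$ depending only on $n$ and $\Lambda$.

For instance, $\{x_n>0,\ t<0\}\cup\{x_n>1\}$ is $L^p$-solvable. It is not BMO-solvable, and its reflection in time is not $L^p$-solvable. Above a Lip(1,1/2) graph, by contrast, the heat equation and its adjoint are always solvable together \cite[Theorem 1.2]{BHMN1}.
\end{remark}

\begin{remark}
For Lip(1,1/2) graphs, Theorem \ref{tmain} is a restatement of the results of \cite{LM,BHMN1}. We use \cite{LM} in the proof of sufficiency, while necessity is proved directly. The theorems of \cite{BHMN2,BHHW} are not special cases of ours, since they assume more about the motion but do not require exterior corkscrews. We do not identify the best $p$.
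\end{remark}

\begin{remark}
In our setting $\sigma$ need not be doubling, and the Bourgain-type lower bound for caloric measure fails. Two arguments take their place. The first is a dichotomy for dyadic cubes (Lemma \ref{lswept}): either the boundary lingers in a cube, or it sweeps across it, and runs of swept cubes die out geometrically. The second is a form of the ampleness criterion of \cite{BL,GH1} which needs no backwards thickness (Claim 2 below).

Several other ingredients are borrowed. The construction of interior graphs follows the pattern of \cite{DJ,HLN1,BHHLN}. The integration by parts behind \eqref{ident} is that of Lewis and Nystr\"om \cite{LN}, as used in \cite{BHMN1}. The test function built from a maximal function in Section \ref{s4} comes from \cite{DKP,HLe,GH2}.
\end{remark}

The rest of this section fixes notation. Section \ref{s2} contains the quoted results and the geometric lemmas. Theorem \ref{tmain} is proved in Section \ref{s3}, and Theorem \ref{tbmo} in Section \ref{s4}.

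\medskip
\noindent\textbf{Notation and Definitions.}
\emph{From here on we reverse the direction of time}, so that Brownian motion runs forwards. Thus $v$ solves $(\partial_t+\Delta)v=0$, and $\omega^{\bX}$ is the exit distribution from $\Om$ of space-time Brownian motion with generator $\partial_t+\Delta$, started at $\bX$; see \cite{Do}. Condition \eqref{carl} is unchanged, while \eqref{growth} and \eqref{back} become
\begin{align}
\ds(X,t+h)&\ge\ds(X,t)-M\sqrt h &&((X,t)\in\ree,\ h>0),\tag{H}\\
\ds(x,t+h)&\le M\sqrt h &&((x,t)\in\Sigma,\ h>0).\tag{T}
\end{align}

\begin{itemize}
\item The constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend on $n$, $\Lambda$, the constants in the hypotheses in force, and parameters fixed earlier in the argument.
\item We put $\delta(\bX):=\dist(\bX,\ree\setminus\Om)$, using the parabolic distance. Then $\delta\le\ds$. The function $\ds$ is $1$-Lipschitz in $X$ and is lower semicontinuous.
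\item The letters $I,J$ denote parabolic dyadic cubes of $\ree$, with side $\ell(I)\le R_0$, duration $\ell(I)^2$ and center $\bx_I=(x_I,t_I)$. We put $m(I):=\ell(I)^{n+1}$.
\item For $A\ge1$ we put $AI:=Q_{An\ell(I)}(\bx_I)$, and $I^*:=1I=:B_I\times T_I$. Then $AI\subset AJ$ if $I\subset J$, and $Q_{\ell(I)}(\bx)\subset I^*$ if $\bx\in I$.
\item We use without comment that Brownian motion stays within $cr$ of a prescribed path of speed $\lesssim1/r$ and duration $\lesssim r^2$, with probability $\gtrsim1$.
\end{itemize}

\begin{definition}[\textbf{Flatness of the slices}]
For a ball $B\subset\re^n$, let $\alpha_t(B):=\inf_H|(\Om_t\triangle H)\cap B|/|B|$, where $H$ runs over all half-spaces of $\re^n$. Put $\alpha(B\times T):=\fint_T\alpha_t(B)\,dt$.
\end{definition}

If $Q\subset Q'$ are cylinders of comparable size, then $\gamma(Q)\lesssim\gamma(Q')$ and $\alpha(Q)\lesssim\alpha(Q')$. Hence, for any fixed $A\geq 1$, \eqref{carl} is equivalent to
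\begin{equation}\label{dcarl}
\sum_{I\subset J}\gamma(AI)^2m(I)\lesssim m(J)\qquad\text{for all }J.
\end{equation}

\begin{definition}[\textbf{Stations and ampleness}]
A pair $(\bY,r)$, with $\bY=(Y,s)$, is a \emph{$K$-station} if
\[
r\le\ds(Y,t)\le Kr\qquad\text{for } s\le t\le s+r^2 .
\]
Caloric measure is \emph{ample at stations} if for each $K$ there are $c,C>0$ such that, for every $K$-station and every Borel set $S$,
\[
\sigma(S)\le cr^{n+1}\ \Longrightarrow\ \omega^{\bY}\big(Q_{Cr}(\bY)\setminus S\big)\ge c .
\]
\end{definition}

\begin{definition}[\textbf{Active and swept cubes}]
Fix an integer $k_0$ with $2^{k_0}\ge4n^2+4$, and put $\eta:=4^{-k_0}$. We call $I$ a \emph{boundary cube} if $I^*$ meets $\partial\Om$. A boundary cube is \emph{active} if there are points
\[
(X_1,t_1)\in2I\cap\Om,\quad(X_2,t_2)\in2I\setminus\Om,\quad\text{with }t_2\ge t_1+\eta\,\ell(I)^2 .
\]
Otherwise it is \emph{swept}. If $I$ is swept, $\mathcal S(I)$ denotes the family of cubes $I'\subset I$ such that $I'$ and all cubes between $I'$ and $I$ are swept.
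\end{definition}

\section{Preliminaries}\label{s2}

Throughout, $\Om$ has regular slices. The two corkscrew conditions imply $\Hc(\partial\Om_t\cap B(x,r))\gtrsim r^{n-1}$ for $x\in\partial\Om_t$ and $r\lesssim R_0$; see \cite[Lemma 2.3]{Ba}. Thus each $\partial\Om_t$ is ADR. Note also that $\ds\lesssim R_0$. For every ball $B$ of radius $r$, every Borel set $T$ of times and $0<\eps<1$, we have
\begin{equation}\label{upper}
\sigma(B\times T)\lesssim r^{n-1}|T|,\qquad |B\cap\{0<\ds(\cdot,t)<\eps r\}|\lesssim\eps r^n .
\end{equation}

We quote two theorems. The first concerns a single slice. Its first part is due to David and Jerison \cite{DJ}; see \cite[Theorem 2.4]{Ba} for this formulation (the construction does not use connectivity). Its second part then follows from \cite{DS}.

\begin{theorem}\label{tDJ}
The following hold uniformly in $t$.
\begin{enumerate}
\item If $Y\in\Om_t$ and $\rho=\ds(Y,t)$, there is a Lipschitz domain $D$, of bounded Lipschitz character, with $Y\in D\subset\Om_t\cap B(Y,C\rho)$ and $\Hc(\partial D\cap\partial\Om_t)\ge c\rho^{n-1}$.
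\item Let $\beta_t(x,r):=\inf_Pr^{-n}\int_{\partial\Om_t\cap B(x,r)}\dist(\cdot,P)\,d\Hc$, the infimum being over hyperplanes. Then $\beta_t^2\,d\Hc\,dr/r$ is a Carleson measure on $\partial\Om_t\times(0,R_0)$.
\end{enumerate}
\end{theorem}

The second is the theorem of Lewis and Murray \cite{LM}, with its hypothesis in the form given in \cite{HLN2}; see \cite[Theorem 1.2]{BHMN1}. Its last assertion follows from the $A_\infty$ property by Harnack chains in the graph domain.

\begin{theorem}\label{tLM}
Let $\Om'$ be the region above a Lip(1,1/2) graph $G$, with surface measure $\nu$, and put
\[
\beta(\by,r)^2:=\inf_P\ r^{-n-3}\int_{Q_r(\by)}\dist(x,P)^2\,d\nu(x,t),
\]
where $P$ runs over hyperplanes of $\re^n$. If $\beta^2d\nu\,dr/r$ is a Carleson measure, then caloric measure for $\Om'$ is parabolic $A_\infty$ with respect to $\nu$.

In particular, let $\bZ=(Z,s)\in\Om'$ with $\dist(\bZ,G)\ge\eps r$, and let $F\subset G\cap Q_r(\bZ)\cap\{t\ge s+\eps r^2\}$ with $\nu(F)\ge\eps r^{n+1}$. Then $\omega_{\Om'}^{\bZ}(F)\ge c$, where $c>0$ depends only on $n$, $\eps$, the Lipschitz constant and the Carleson norm.
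\end{theorem}

Next, let $B^+$ be one of the halves into which a ball $B$ is cut by a hyperplane $P$ through its center. The weighted Poincar\'e inequality $\inf_c\int_{B^+}|g-c|\lesssim\int_{B^+}\dist(\cdot,\partial B^+)|\nabla g|$ (see \cite{BS}) extends by approximation to $g=1_{\Om_t}$, and gives
\begin{equation}\label{poin}
\min\big(|B^+\cap\Om_t|,\,|B^+\setminus\Om_t|\big)\lesssim\int_{B\cap\partial\Om_t}\dist(x,P)\,d\Hc(x).
\end{equation}

\begin{lemma}\label{lflat}
For each $A\geq1$ and every $J$, $\ \sum_{I\subset J}\alpha(AI)^2m(I)\le C_A\,m(J)$.
\end{lemma}

\begin{proof}
Let $B$ have radius $r<R_0/10$. If $B$ misses $\partial\Om_t$, then $\alpha_t(B)=0$. Otherwise take $x\in B\cap\partial\Om_t$, and let $P$ be optimal for $\beta_t(x,10r)$. If $P$ misses $B(x,r)$, then $\beta_t(x,10r)\gtrsim1$. If not, apply \eqref{poin} to both halves of a ball of radius $3r$ centered on $P\cap B(x,r)$. In either case $\alpha_t(B)\lesssim\beta_t(x,10r)$. Now use Theorem \ref{tDJ}(2), integrate in $t$, and apply Jensen's inequality.
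\end{proof}

\emph{In the remaining lemmas of this section we assume} (H).

\begin{lemma}[Persistence]\label{lpers}
Let $r\lesssim R_0$.
\begin{enumerate}
\item If $X\in\overline{\Om_t}$, the future half of $Q_r(X,t)$ contains a cylinder of radius $cr$ lying in $\Om$. If $X\notin\Om_t$, the past half contains a cylinder of radius $cr$ disjoint from $\Om$.
\item If $\ds(X,t)\ge r$, and $\ds(X,s)\le r/2$ for some $s\in(t-r^2,t)$, then $\gamma(Q_{2r}(X,t))\ge c$.
\item If $((Y,s),r)$ is a $K$-station, then $U:=B(Y,(K+2)r)\times[s+r^2/4,\,s+r^2/2]$ satisfies $\sigma(U)\ge cr^{n+1}$ and $\omega^{(Y,s)}(U)\ge c_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $X\in\overline{\Om_t}$, then $B(X,r)\cap\Om_t$ contains a ball of radius $\approx r$. By (H), the concentric ball of half the radius stays in $\Om$ for a time $\approx r^2$. If $X\notin\Om_t$, then $B(X,r)\setminus\Om_t$ contains a ball $2B$ of radius $\approx r$. Should $B$ meet $\Om_s$ for some $s<t$, then $2B$ contains a point where $\ds(\cdot,s)\gtrsim r$. This point is not in $\Om_t$, so (H) gives $t-s\gtrsim r^2$.

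(2) Apply (1), with radius $r/4$, at a point of $\overline B(X,r/2)\setminus\Om_s$. We get a cylinder of radius $\approx r$ in $Q_{2r}(X,t)\setminus\Om$ whose base lies in $B(X,3r/4)$. By (H), this base lies in $\Om_{t'}$ for $t\le t'\le t+(r/4M)^2$.

(3) The first bound follows from ADR of the slices. For the second, let the path stay in $B(Y,r/2)$ until time $s+r^2/4$. Then let it move, within $B(Y,(K+2)r)$, so as to be in an exterior corkscrew ball of $\Om_{s+r^2/2}$ at time $s+r^2/2$.
\end{proof}

\begin{lemma}[Active and swept cubes]\label{lswept}
\leavevmode
\begin{enumerate}
\item If $I$ is active, there is a $C$-station $(\bY,r)$ with $r\approx\ell(I)$ and $\bY\in CI$. Hence $\sigma(A_0I)\gtrsim m(I)$ for a constant $A_0\ge1$.
\item If $I$ is swept, then $\gamma(2I)\gtrsim1$, and the cubes of $\mathcal S(I)$ of side $2^{-j}\ell(I)$ satisfy $\sum m(I')\lesssim2^{-j/k_0}m(I)$.
\item The boundary cubes of any one side contained in $J$ satisfy $\sum m(I)\lesssim m(J)$.
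\item For $\eps>0$, every Borel set $E\subset\partial\Om$ can be covered by cylinders centered on $E$ whose radii satisfy $\sum r_i^{n+1}\le C\sigma(E)+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell=\ell(I)$.

(1) Take $Y\in B(X_1,\ell)$ with $\ds(Y,t_1)\gtrsim\ell$. We have $\ds(Y,t_2)\lesssim\ell$. Applying (H) on $[t_1,t]$ and on $[t,t_2]$, we get $\ds(Y,t)\approx\ell$ for $t_1\le t\le t_1+c\ell^2$.

(2) The cylinder $I^*$ contains points of $\Om$ and of its complement. Since $I$ is not active, for times $t$ in the range of $2I$ we have
\begin{equation}\label{sweep}
\begin{aligned}
2B_I\subset\Om_t\quad&\text{if }t\ge\sup T_I+\eta\ell^2,\\
2B_I\cap\Om_t=\emptyset\quad&\text{if }t\le\inf T_I-\eta\ell^2 .
\end{aligned}
\end{equation}
Hence $\gamma(2I)\gtrsim1$.

Let $\tau$ be the infimum of the times occurring in $I^*\cap\Om$. No point of $I^*\setminus\Om$ is later than $\tau+\eta\ell^2$. So if $I'\subset I$ is a boundary cube, then $T_{I'}$ meets $[\tau,\tau+\eta\ell^2]$. When $\ell(I')=2^{-k_0}\ell$, this leaves at most $2n^2+2$ positions in time and $2^{k_0n}$ positions in space. These cubes therefore have $\sum m(I')\le(2n^2+2)2^{-k_0}m(I)\le m(I)/2$. Iteration gives the assertion.

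(3) For active cubes this follows from (1) and \eqref{upper}. A swept cube in $J$ belongs to some $\mathcal S(I)$, where $I$ is either $J$ or a child of an active cube. Sum over the generation of $I$, using (2).

(4) At a point lying in arbitrarily small active cubes, $\sigma(Q_r(\bx))\gtrsim r^{n+1}$ for arbitrarily small $r$. Cover these points of $E$ by Vitali's lemma, inside an open set of measure close to $\sigma(E)$. Every other point of $E$ lies, for some swept $I$, in cubes of $\mathcal S(I)$ of every generation. By (2), such points can be covered with $\sum r_i^{n+1}$ arbitrarily small.
\end{proof}

The next lemma substitutes for Harnack chains wherever the slices are flat.

\begin{lemma}[Corridors]\label{lcorr}
For $0<\eps<1$ there are $A,c>0$ with the following property. Let $\bX_i=(X_i,t_i)$, $i=1,2$, satisfy
\[
t_2-t_1=r^2\le(cR_0)^2,\quad|X_1-X_2|\le r/\eps,\quad\delta(\bX_i)\ge\eps r,\quad\alpha(Q_{Ar}(\bX_1))\le c .
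\]
Then $\bX_1$ is joined to $\bX_2$ by a path $(X(t),t)$, of speed at most $1/(cr)$, on which $\delta\ge cr$.
\end{lemma}

\begin{proof}
Choose $X^*$ with $|X^*-X_1|\lesssim r$ and $\ds(X^*,t_1)\ge2Mr$. Then $\ds(X^*,t)\ge r$ on $[t_1,t_2]$. Fix $A\geq4$ so that $X_2,X^*\in B(X_1,Ar/2)$, and put $\theta:=(\eps/16M)^2$. By Chebyshev's inequality there are times
\[
s_1\in(t_1,t_1+\theta r^2),\qquad s_2\in(t_2-2\theta r^2,t_2-\theta r^2)
\]
at which $\alpha_{s_i}(B(X_1,Ar))$ is as small as we wish, provided that $c$ is small.

Let $H$ be a half-space approximating $\Om_{s_i}$. The balls of radius $\eps r$ about $X_i$ and $X^*$ lie in $\Om_{s_i}$. Hence both points, and so the whole segment joining them, lie at depth at least $\eps r/2$ in $H$. The exterior corkscrew condition then forces $\ds(\cdot,s_i)\ge\eps r/4$ on this segment. By (H), $\ds\ge\eps r/8$ on the segment during $[s_i,s_i+\theta r^2]$.

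Move from $X_1$ to $X^*$ during the first of these intervals and from $X^*$ to $X_2$ during the second, and rest at all other times. Then $\ds\ge\eps r/8$ along the path, even after it is extended by $(\eps r)^2$ at each end. Since the speed is $\lesssim1/r$, we get $\delta\gtrsim r$ on $[t_1,t_2]$.
\end{proof}

We close with two real variable lemmas. The first is a standard telescoping argument, and the second is a variant of the John-Nirenberg lemma for Carleson measures.

\begin{lemma}\label{ltel}
Let $\T$ be the family of cubes of side at most $\ell$ that meet a set $F$. Suppose that functions $L_I$ and numbers $\epsilon(I)$, $I\in\T$, satisfy $|L_I|\lesssim\ell(I)$ on $AI$, and
\[
|L_I-L_{I'}|\lesssim\epsilon(I)\ell(I)\ \text{ on }AI\cap AI'\quad\text{whenever }I'\in\T,\ \ell(I')=\ell(I)/2 .
\]
Then, pointwise, $\ \sum_{I\in\T}\ell(I)^{-2}L_I^2\,1_{AI}\lesssim1+\sum_{I\in\T}\epsilon(I)^21_{AI}$.
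\end{lemma}

\begin{proof}
Fix $\by$, and consider only those $I\in\T$ with $\by\in AI$. There are boundedly many of each side. Their sides form a block of consecutive dyadic numbers, with infimum $\ell_{\by}\ge0$. Telescope from $I$ through one such cube of each smaller side, and apply Cauchy-Schwarz:
\[
\frac{L_I(\by)^2}{\ell(I)^2}\lesssim\frac{\ell_{\by}^2}{\ell(I)^2}+\sum_{\ell(I')\le\ell(I)}\epsilon(I')^2\,\frac{\ell(I')}{\ell(I)} .
\]
Now sum over $I$.
\end{proof}

\begin{lemma}\label{lJN}
Let $0\le a(I)\lesssim1$, with $a(I)=0$ unless $I$ is active. Suppose that for each active $J$ there is a Borel set $F_J\subset CJ$ with $\sigma(F_J)\gtrsim m(J)$ and
\begin{equation}\label{JNhyp}
\sum_{\ell(I)\le\ell(J),\ (2A_0)I\cap F_J\ne\emptyset}a(I)\,m(I)\lesssim m(J).
\end{equation}
Then $\sum_{I\subset J_0}a(I)m(I)\lesssim m(J_0)$ for every cube $J_0$.
\end{lemma}

\begin{proof}
We may assume that $a$ is supported on finitely many subcubes of $J_0$. Choose $C/\ell(I)$-Lipschitz functions $\chi_I$ with $1_{A_0I}\le\chi_I\le1_{(2A_0)I}$. Put $S:=\sum a(I)\chi_I$, and let $S_\ell$ be the part of the sum with $\ell(I)\ge\ell$. Then $S_\ell$ is $C/\ell$-Lipschitz, and $S_\ell-S_{2\ell}\le C$. By \eqref{JNhyp} and Chebyshev's inequality, after discarding at most half of $F_J$ we have $S-S_{\ell(J)}\le C$ on $F_J$.

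Suppose that $S(\bx)>\lambda>0$, and let $\ell$ be the largest dyadic number with $S_\ell(\bx)>\lambda$. Then $S_\ell(\bx)\le\lambda+C$, and $\bx\in(2A_0)J$ for some active $J\subset J_0$ of side $\ell$. Hence $|S-\lambda|\le C$ on $F_J\subset Q_{C\ell}(\bx)$. Vitali's lemma and \eqref{upper} give
\[
\sigma\{S>\lambda\}\lesssim\sigma\big(CJ_0\cap\{|S-\lambda|\le C\}\big).
\]
Integrating in $\lambda$, we get $\int S\,d\sigma\lesssim m(J_0)$. Lemma \ref{lswept}(1) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{tmain}}\label{s3}

The proof rests on four claims.

\medskip
\noindent\textbf{Claim 1.} If (c) holds, then caloric measure is ample at stations.

\smallskip
\noindent\textbf{Claim 2.} Suppose that (H) holds and that caloric measure is ample at stations. Then there is $p\in(1,\infty)$ such that $\|Nv\|_{L^p(\nu)}\lesssim\|f\|_{L^p(\sigma)}$ for every measure $\nu$ satisfying $\nu(Q_r)\le r^{n+1}$ on all cylinders.

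\smallskip
\noindent\textbf{Claim 3.} Each of (a) and (b) implies (H).

\smallskip
\noindent\textbf{Claim 4.} Suppose that (a) or (b) holds, and let $J$ be active. There is a compact set $F\subset\Sigma\cap CJ$ with $\sigma(F)\gtrsim m(J)$ and
\[
\sum_{I\cap F\ne\emptyset,\ \ell(I)\le\ell(J)}\gamma(I^*)^2m(I)\lesssim m(J).
\]

We first deduce the theorem. Assume (c). Claims 1 and 2, with $\nu=c\sigma$, give (a). Taking instead for $\nu$ the measure $c\,\ds(\bX)^{-1}d\bY$ on $Q_{\ds(\bX)}(\bX)$, we get $|v(\bX)|\lesssim\ds(\bX)^{-(n+1)/p}\|f\|_{L^p(\sigma)}$. This is (b), by duality.

Conversely, assume (a) or (b). Then (H) holds by Claim 3. Put $a(I):=\gamma(2I)^2$ for active $I$. Apart from boundedly many generations, each $I$ in \eqref{JNhyp} has $2I\subset(I')^*$ for some cube $I'$ of comparable side that appears in Claim 4. Thus Lemma \ref{lJN} applies, and
\[
\sum_{I\subset J_0,\ I\text{ active}}\gamma(2I)^2m(I)\lesssim m(J_0).
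\]
An active cube with a swept child has $\gamma(2I)\gtrsim1$. By Lemma \ref{lswept}(2), the swept cubes in $J_0$ therefore satisfy $\sum m(I)\lesssim m(J_0)$. All remaining cubes have $\gamma(I^*)=0$. This proves \eqref{dcarl}, and hence (c).

\begin{proof}[Proof of Claim 1]
Normalize the station so that $r=1$ and $\bY=(Y,0)$. Constants may depend on $K$.

\smallskip
\emph{Step 1: cones in the slices.} Apply Theorem \ref{tDJ}(1) for each $t\in[0,1]$. Every boundary point of the resulting Lipschitz domain is the vertex of an interior truncated cone of fixed size. Its direction may be taken from a fixed finite set, and its top can be joined to $Y$ by a curve that stays away from $\partial\Om_t$. After pigeonholing and a rotation, we obtain $a\in(0,1)$, $0<h\le R_0/2$, and a Borel set $F_0\subset\Sigma\cap(B(Y,C)\times[0,1])$ with $\sigma(F_0)\ge2c_0$. Every $(x,t)\in F_0$ satisfies
\begin{gather}
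\ds(x+\rho e_n,t)\ge a\rho\qquad(0<\rho\le h),\label{cone}\\
\text{$Y$ is joined to $x+he_n$ by a curve of length $<C$ on which $\ds(\cdot,t)>c$.}\label{join}
\end{gather}
Here $a,h,c_0\approx1$. Let $\sigma(S)\le c_0$. We shall show that $\omega^{\bY}(F_0\setminus S)\gtrsim1$.

\smallskip
\emph{Step 2: cones in space-time.} Let $\kappa\le a/(2M)$ be small. Call $(x,t)\in F_0$ \emph{bad} if
\[
\ds(x+\rho e_n,s)<a\rho/2\quad\text{for some }\rho\le h\text{ and some }s\in(t-\kappa^2\rho^2,t).
\]
Assign such a point to the cube $I\ni(x,t)$ with $\rho\le\ell:=\ell(I)<2\rho$. By Lemma \ref{lpers}(2), $\gamma(2I)\ge c$, with $c$ independent of $\kappa$.

Fix an $a\ell/20$-net in $2B_I$. For some point $X'$ of the net, the function $g:=\min(\ds(X',\cdot),\ell)$ satisfies $g(t)-g(s)\ge a\ell/7$. Suppose that there are $j$ disjoint intervals $[s,t]$ of this kind for the same $I$ and $X'$. The gaps between them have total length at most $2\ell^2$. So (H) and Cauchy-Schwarz give
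\[
ja\ell/7-M\sqrt{2j}\,\ell\le\ell,
\]
and hence $j\le C$. By taking a maximal disjoint family, we see that the times of the bad points assigned to $I$ lie in boundedly many intervals of length $3\kappa^2\ell^2$. By \eqref{upper}, these points have measure at most $C\kappa^2m(I)$. By \eqref{dcarl}, all bad points together have measure at most $C\kappa^2$.

Fix $\kappa$ so small that $F_0\setminus S$ contains a compact set $F_1$ with no bad points and with $\sigma(F_1)\ge c_0/2$. For $(x,t)\in F_1$ and $\rho\le h$, we have $\ds(x+\rho e_n,s)\ge a\rho/2$ whenever $|s-t|<\kappa^2\rho^2$; for $s\ge t$ this follows from (H). Let $\pi$ be the projection that deletes the coordinate $x_n$. Then
\begin{equation}\label{pcone}
\{\bZ:\ \kappa^{-1}\|\pi\bZ-\pi\bx\|<Z_n-x_n\le h\}\subset\Om\qquad(\bx\in F_1).
\end{equation}

Let $\ell_0\ll h$ be a dyadic number, to be fixed in Step 4. Until then, no constant depends on $\ell_0$. By Lemma \ref{lswept}(3), there is a cube $J$ of side $\ell_0$ such that $F:=F_1\cap\overline J$ has $\sigma(F)\gtrsim\ell_0^{n+1}$.

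\smallskip
\emph{Step 3: a regular graph through $F$.} Put
\[
\phi(\mathbf z):=\min_{\bx\in F}\big(x_n+\kappa^{-1}\|\mathbf z-\pi\bx\|\big).
\]
By \eqref{pcone}, the graph of $\phi$ contains $F$, and every point above the graph and within $h/2$ of $F$ lies in $\Om$. Let $\{\varphi_j\}$ be a parabolic Whitney partition of unity for the complement of $\pi F$. Define $\psi:=\phi$ on $\pi F$, and $\psi:=\sum_j\varphi_j\sup_{\operatorname{supp}\varphi_j}\phi$ elsewhere. Then $\psi\ge\phi$, the function $\psi$ is Lip(1,1/2), and
\begin{equation}\label{whit}
|\nabla^2\psi|+|\partial_t\psi|\lesssim1/\dist(\cdot,\pi F).
\end{equation}
We show that the graph $G$ of $\psi$ satisfies the hypothesis of Theorem \ref{tLM}.

Let $\T$ be the family of cubes of side at most $\ell_0$ that meet $F$. For $I\in\T$, put $\epsilon(I):=\gamma(6I)+\alpha(6I)$. Choosing a typical slice, and approximating it by a half-space $H_I$, we get
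\[
\fint_{6I}|1_\Om-1_{H_I\times\re}|\lesssim\epsilon(I).
\]
We may assume that $\partial H_I$ meets $B_I$. Indeed, if $\epsilon(I)$ is small, this is forced by the two cylinders of Lemma \ref{lpers}(1); otherwise any half-space will do.

Let $L_I$ be the signed distance to $\partial H_I$. If $I'\in\T$ has half the side of $I$ and $2I'$ meets $2I$, then $6I'\subset6I$. Hence $|(H_I\triangle H_{I'})\cap2B_{I'}|\lesssim\epsilon(I)\ell(I)^n$. By elementary geometry, $|L_I-L_{I'}|\lesssim\epsilon(I)\ell(I)$ on $2I$. So Lemma \ref{ltel} applies with $A=2$. Integrate its conclusion against the surface measure $\nu$ of $G$, and use \eqref{dcarl} and Lemma \ref{lflat}. For every cylinder $Q_R$ we obtain
\begin{equation}\label{Gpack}
\sum_{I\in\T,\ \ell(I)\le R}\ell(I)^{-2}\int_{2I\cap Q_R}L_I^2\,d\nu\lesssim R^{n+1}.
\end{equation}

For $\by\in G$, let $D(\by):=\dist(\by,F)$. We estimate $\beta(\by,r)$ in three ranges.
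\begin{itemize}
\item If $r\le D(\by)$, then $\beta(\by,r)\lesssim r/D(\by)$ by \eqref{whit}.
\item If $D(\by)<r\le\ell_0$, then $Q_r(\by)\subset2I$ for some $I\in\T$ with $r\le\ell(I)<2r$, and we use \eqref{Gpack}.
\item If $r>\max(D(\by),\ell_0)$, we use $\beta\lesssim1$ and $\nu\{D<r\}\lesssim r^{n+1}$.
\end{itemize}
Each range contributes a Carleson measure of norm $\lesssim1$, as required.

\smallskip
\emph{Step 4: reaching $F$.} Let $(x',t')$ be an earliest point of $F$, and put $\bZ_0:=(x'+\ell_0e_n,t')$. This point lies above $G$, at distance $\gtrsim\ell_0$ from it. By \eqref{upper}, at least half of the measure of $F$ lies later than $t'+c\ell_0^2$. Also $\nu=\sigma$ on $F$. By Theorem \ref{tLM}, there are $c_1,c_2>0$ such that Brownian motion started at any $\bZ\in Q_{c_1\ell_0}(\bZ_0)$ first hits $G$ in $F$ with probability at least $c_2$.

This takes time at most $2\ell_0^2$. Fix $\ell_0$ so small that the probability of moving a distance $h/4$ in that time is less than $c_2/2$. The remaining paths stay in $\Om$ until they hit $F$. Hence $\omega^{\bZ}(F)\ge c_2/2$.

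Finally, start at $\bY$ and wait near $Y$ until time $t'$. Then follow the curve in \eqref{join}, and the axis in \eqref{cone} down to $x'+\ell_0e_n$. Along this route $\ds(\cdot,t')\gtrsim1$, and by (H) the bound persists for a time $\gtrsim1$. So $Q_{c_1\ell_0}(\bZ_0)$ is reached inside $\Om$ with probability $\gtrsim1$. The Markov property gives $\omega^{\bY}(F)\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Claim 2]
The function $Nv$ is the supremum of countably many functions $|v(\bY_i)|\,1_{Q^i}$, where $Q^i:=Q_{2\ds(\bY_i)}(\bY_i)$. Take finitely many of the $\bY_i$, disjoint Borel sets $E_i\subset Q^i$, and a bounded function $g\ge0$ supported in $\bigcup E_i$. Let $\mu$ be the measure with mass $\int_{E_i}g\,d\nu$ at $\bY_i$, and put $\omega:=\int\omega^{\bY}d\mu(\bY)$. By duality, it suffices to prove that, for some fixed $q>1$,
\begin{equation}\label{goal}
\omega=k\sigma,\qquad\|k\|_{L^q(\sigma)}\lesssim\|g\|_{L^q(\nu)} .
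\end{equation}

Let $k$ be the density of the absolutely continuous part of $\omega$. With $c_*$ a small constant, define
\[
\tau_\lambda:=\lambda1_{\{k>c_*\lambda\}}\,\sigma+g1_{\{g>c_*\lambda\}}\,\nu .
\]
The main point is the implication
\begin{equation}\label{key}
\omega(Q_r(\bx))>\lambda r^{n+1}\ \Longrightarrow\ \tau_\lambda(Q_R(\bx))\gtrsim\lambda R^{n+1}\ \text{ for some }R\ge r .
\end{equation}

To prove it, let $\by=(y,s)$ be a latest point of the compact set $\overline{Q_r(\bx)}\setminus\Om$, and put $P_R:=\overline B(y,R)\times[s-R^2,s]$. If $\bY_i\in P_R$, then $\ds(\bY_i)\le(M+1)R$ by (H). Thus $\mu(P_R)\le\int_{Q_{CR}(\by)}g\,d\nu$. Let $c_0$ be a small constant. If $\mu(P_R)>c_0\lambda R^{n+1}$ for some $R\ge2r$, then \eqref{key} follows, provided that $c_*\ll c_0$. We may therefore assume that
\begin{equation}\label{nosource}
\mu(P_R)\le c_0\lambda R^{n+1}\qquad(R\ge2r).
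\end{equation}

Start Brownian paths according to $\mu$, and stop them when they leave $\Om$. Let $V(R)$ be the mass of the stopped paths that meet $P_R$. Then $V(2r)\ge\omega(Q_r(\bx))$. Choose $R\ge2r$ at which $R^{-n-1}V(R)$ is at least half of its supremum over $[2r,\infty)$. Then
\begin{equation}\label{doub}
V(R)\gtrsim\lambda R^{n+1},\qquad V(2^jR)\le2\cdot2^{j(n+1)}V(R)\quad(j\ge0).
\end{equation}
A path travels a distance $2^{j-1}R$ within time $3R^2$ with probability at most $Ce^{-c4^j}$. From the paths that meet $P_R$, we discard three classes, each of mass at most $V(R)/4$.
\begin{enumerate}
\item Paths that start at time $s-3R^2$ or later. By \eqref{nosource}, their mass is $\lesssim c_0\lambda R^{n+1}\sum_j2^{j(n+1)}e^{-c4^j}$. This fixes $c_0$.
\item Other paths that are farther than $2^{j_0}R$ from $y$ at time $s-3R^2$. By the Markov property and \eqref{doub}, their mass is $\lesssim V(R)\sum_{j\ge j_0}2^{j(n+1)}e^{-c4^j}$. This fixes $j_0\ge1$.
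\item Other paths that, at time $s-2R^2$, lie outside $B(y,R/\eps)$ or in $\{0<\ds<\eps R\}$. By the Markov property at time $s-3R^2$ and \eqref{upper}, their mass is at most $o(1)V(2^{j_0}R)$ as $\eps\to0$. This fixes $\eps$.
\end{enumerate}

Thus a mass $\gtrsim\lambda R^{n+1}$ of paths survives until time $s-2R^2$, and is then at points $\bY$ with $|Y-y|\le R/\eps$ and $\ds(\bY)\ge\eps R$. Since $\by\notin\Om$, condition (H) shows that each $(\bY,\eps R/2M)$ is a $C$-station. By ampleness and the Markov property,
\[
\omega(Q_{CR}(\by)\setminus S)\ge c_1\lambda R^{n+1}\qquad\text{whenever }\sigma(S)\le c_1R^{n+1}.
\]
Let $S$ be the union of $Q_{CR}(\by)\cap\{k>c_*\lambda\}$ and a $\sigma$-null set carrying the singular part of $\omega$. The left side is then at most $Cc_*\lambda R^{n+1}$. So $\sigma(S)>c_1R^{n+1}$ if $c_*$ is small, and \eqref{key} is proved.

Now let $O_\lambda:=\{\bx:\sup_rr^{-n-1}\omega(Q_r(\bx))>\lambda\}$. For $\bx\in O_\lambda$, apply \eqref{key} with a radius $r$ that exceeds half the supremum of all radii satisfying its hypothesis. Then
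\[
\omega(Q_{5R}(\bx))\le\lambda(5R)^{n+1}\lesssim\tau_\lambda(Q_R(\bx)).
\]
The radii $R$ are bounded, because $\tau_\lambda$ is finite. Vitali's lemma gives
\begin{equation}\label{goodl}
\omega(O_\lambda)\lesssim\lambda\,\sigma\{k>c_*\lambda\}+\int_{\{g>c_*\lambda\}}g\,d\nu .
\end{equation}
The right side tends to $0$ as $\lambda\to\infty$. On the other hand, Lemma \ref{lswept}(4) gives $\omega(E\setminus O_\lambda)\le C_1\lambda\,\sigma(E)$ for every Borel set $E$. Hence $\omega=k\sigma$, and $\{k>C_1\lambda\}\subset O_\lambda$ up to a null set.

We finish as in Gehring's lemma. Multiply \eqref{goodl} by $\theta\lambda^{\theta-1}$, where $0<\theta<1$, and integrate over $0<\lambda<\lambda_0$. With $C$ independent of $\theta$ and $\lambda_0$, this gives
\[
\int k\min(k,\lambda_0)^\theta d\sigma\le C\theta\int k\min(k,\lambda_0)^\theta d\sigma+C\int g^{1+\theta}d\nu .
\]
The left side is finite. Take $\theta=1/(2C)$ and let $\lambda_0\to\infty$ to obtain \eqref{goal}.
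\end{proof}

\begin{proof}[Proof of Claim 3]
Suppose that (H) fails with $M=2K$, where $K$ is large. We first find $x,t,\ell$ such that
\begin{equation}\label{trap}
B(x,K\ell)\times[t,t+\ell^2/4)\subset\Om,\qquad(x,t+\ell^2)\notin\Om .
\end{equation}
Take $X,t,h$ violating (H). Replacing $X$ by a nearest point of $\re^n\setminus\Om_{t+h}$, we may assume that $\ds(X,t+h)=0$ and $\ds(X,t)>2K\sqrt h$. For $0\le\rho\le2K\sqrt h$, let $h(\rho)$ be the least $h'>0$ with $\ds(X,t+h')\le\rho$. By lower semicontinuity it exists and is positive. It is nonincreasing in $\rho$, and $h(0)\le h$.

Put $\rho_0:=0$ and $\rho_{j+1}:=\rho_j+K\sqrt{h(\rho_j)}$. Stop at the first $j$ for which $h(\rho_{j+1})\ge h(\rho_j)/4$. Up to that point, all these radii are at most $2K\sqrt h$. The process must stop, since otherwise $0<h(2K\sqrt h)\le h(\rho_j)\to0$. Then \eqref{trap} holds with $\ell^2=h(\rho_j)$ and any $x\in\overline B(X,\rho_j)\setminus\Om_{t+\ell^2}$.

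Let $0\le f\le1$ equal $1$ on $Q_{3\ell}(x,t)$ and vanish outside $Q_{4\ell}(x,t)$. Then $\|f\|_{L^p(\sigma)}^p\lesssim\ell^{n+1}$. The set $B(x,\ell)\setminus\Om_{t+\ell^2}$ contains a ball of radius $c\ell$, and so
\begin{equation}\label{trapv}
v\ge c\quad\text{on }B(x,\ell)\times[t,t+\ell^2/4).
\end{equation}
Under (b), this gives $1\lesssim K^{-(n+1)/p}$. Under (a), we note that $Nv\ge c$ on a set of measure $\gtrsim(K\ell)^{n-1}\ell^2$, so that $K^{n-1}\lesssim1$. In both cases $K$ is bounded.
\end{proof}

\begin{proof}[Proof of Claim 4]
Normalize so that $\ell(J)=1$. Let $((Y,s),r)$ be the station of Lemma \ref{lswept}(1). Put $\bY:=(Y,s+r^2/2)$ and $\omega:=\omega^{\bY}$. Then
\begin{equation}\label{ac}
\omega(E)\lesssim\sigma(E)^{1/p}\qquad\text{for all Borel sets }E .
\end{equation}
This is immediate from (b). Under (a), Harnack's inequality gives $v(\bY)\lesssim v(Y,t)$ for $f\ge0$ and $s+r^2/8<t<s+r^2/4$. Hence $Nv\gtrsim v(\bY)$ on a set of measure $\gtrsim1$, and \eqref{ac} follows.

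\smallskip
\emph{Step 1: the set $F$.} The pair $(\bY,r/2)$ is again a station. Let $U$ be its set from Lemma \ref{lpers}(3), so that $\omega(U)\gtrsim1$. By Vitali's lemma, the set where $\sup_\rho\rho^{-n-1}\omega(Q_\rho(\bx))>\lambda$ has $\sigma$-measure $\lesssim1/\lambda$. By \eqref{ac}, its $\omega$-measure is small when $\lambda$ is large. Also by Vitali's lemma, the set of $\bx\in U$ such that $\omega(Q_{5\rho}(\bx))\le\eps\sigma(Q_\rho(\bx))$ for some $\rho\le1$ has $\omega$-measure $\lesssim\eps$.

So there is a compact set $F\subset\Sigma\cap U$ with $\omega(F)\gtrsim1$, and hence $\sigma(F)\gtrsim1$, such that for all $\bx\in F$
\begin{equation}\label{dens}
\omega(Q_\rho(\bx))\lesssim\rho^{n+1}\quad(\rho>0),\qquad\omega(Q_{5\rho}(\bx))\gtrsim\sigma(Q_\rho(\bx))\quad(\rho\le1).
\end{equation}
Let $\T$ be the family of cubes of side at most $1$ that meet $F$, and put $D:=\dist(\cdot,F)$.

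Let $u$ be the density of Brownian motion started at $\bY$ and killed on leaving $\Om$, with $u=0$ outside $\Om$. If $\Gamma$ is the heat kernel, then $u=\Gamma(\cdot-\bY)-\Gamma*\omega$ almost everywhere. Thus $(\Delta-\partial_t)u=\omega$ away from $\bY$. We claim that, for some $\theta>0$,
\begin{equation}\label{ubound}
u\lesssim\rho\,(\delta/\rho)^\theta\le\rho\quad\text{on }Q_\rho(\bx),\qquad\bx\in F,\ \rho\le c .
\end{equation}

To see this, let $u_\rho$ be a mollification of $u$ at a small multiple of the scale $\rho$. By Lemma \ref{lpers}(1), $u_\rho$ vanishes near some point of $Q_\rho(\bx)$. By \eqref{dens}, on $Q_{3\rho}(\bx)$ we have
\[
|\nabla^2u_\rho|+|\partial_tu_\rho|\lesssim1+\int(\rho+\|\by-\bx\|)^{-n-2}d\omega(\by)\lesssim1/\rho .
\]
So $u_\rho\lesssim\rho$ there. Since $u$ is a subsolution, $u\lesssim\rho$ on $Q_\rho(\bx)$. Next, let $\by\notin\Om$. By Lemma \ref{lpers}(1), $u$ vanishes on a cylinder of radius $c\rho'$ in the past half of $Q_{\rho'}(\by)$. The weak Harnack inequality then gives $\sup_{Q_{c\rho'}(\by)}u\le(1-c)\sup_{Q_{\rho'}(\by)}u$. Iteration yields \eqref{ubound}.

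\smallskip
\emph{Step 2: a square function estimate.} For each $\eps\in(0,1)$,
\begin{equation}\label{sq}
\iint_{\{D<c,\ \delta>\eps D\}}u\,|\nabla^2u|^2\le C_\eps .
\end{equation}
We have no control yet on the motion of the boundary away from $F$. So, instead of cutting off near that part of the boundary, we remove it from the equation.

Cover $\{0<D<2c\}$ by cylinders $Q_j$ whose radius $r_j$ is $\eps/100$ times the value of $D$ at the center, and whose concentric dilates $10Q_j$ have bounded overlap. Take a partition of unity $\{\varphi_j\}$ subordinate to $\{2Q_j\}$. The function
\[
h_j:=u+\Gamma*(\omega|_{4Q_j})
\]
is nonnegative and caloric in $4Q_j$. The average of $h_j-u$ over $4Q_j$ is $\lesssim r_j^{-n}\omega(4Q_j)\lesssim r_j$. Put $w:=\sum\varphi_jh_j$. Then $w=u$ where $\delta>\eps D$. By \eqref{ubound} and interior estimates,
\[
0\le w\lesssim D,\qquad|\nabla w|\lesssim1,\qquad|\nabla^2w|+|w_t|\lesssim1/D .
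\]
On $2Q_i\cap2Q_j$, interior estimates also give
\[
r_j^l\,|\nabla^l(h_i-h_j)|\lesssim r_j^{-n}\big(\omega(4Q_i)+\omega(4Q_j)\big),\qquad l=0,1,2 .
\]
On $2Q_j$, the function $g:=(\partial_t-\Delta)w$ equals $(\partial_t-\Delta)\sum_i\varphi_i(h_i-h_j)$. Therefore
\[
\iint\big(|g|+D|\nabla g|\big)\lesssim\sum_j\omega(4Q_j)\lesssim1 .
\]

With $z:=|\nabla w|^2$, direct differentiation gives
\begin{multline}\label{ident}
2w|\nabla^2w|^2+4ww_t^2=\operatorname{div}\big(w\nabla z-z\nabla w+4ww_t\nabla w\big)-3\partial_t(wz)\\
+(4ww_t-z)g+2w\nabla w\cdot\nabla g .
\end{multline}
The vector field is bounded, $wz\lesssim D$, and the last two terms have integral $\lesssim1$ in absolute value. Integrate \eqref{ident} against a smooth cutoff that equals $1$ on $\{2\rho<D<c\}$ and is supported in $\{\rho<D<2c\}$. The derivatives of the cutoff contribute $\lesssim1+\rho^{-1}|\{D<2\rho\}|$, which is bounded by Lemma \ref{lswept}(3). Letting $\rho\to0$ proves \eqref{sq}.

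\smallskip
\emph{Step 3: good cubes.} For $I\in\T$, write $\ell=\ell(I)$ and
\[
W_A(I):=AI\cap\{\delta>\ell/A\}.
\]
Given $A\ge2$, we shall choose $A'$ large and $c_A$ small. Call $I\in\T$ \emph{$A$-good} if it is active, $\ell\le c_A$, and $\alpha(A'I)\le c_A$. For such $I$, put
\[
e(I)^2:=m(I)^{-1}\iint_{W_{A'}(I)}u\,|\nabla^2u|^2 .
\]
On $W_{A'}(I)$ we have $\delta\approx D\approx\ell$, so these sets have bounded overlap. By \eqref{sq} and Lemma \ref{lflat},
\begin{equation}\label{epack}
\sum_{I\ A\text{-good}}e(I)^2m(I)\ +\sum_{I\in\T\text{ active, not }A\text{-good}}m(I)\ \le C_A .
\end{equation}
We claim that, for $A$-good $I$ and all $\bZ,\bZ'\in W_A(I)$,
\begin{gather}
u(\bZ)\ge c'_A\ell,\label{low}\\
|\nabla u(\bZ')-\nabla u(\bZ)|+\ell^{-1}\big|u(\bZ')-u(\bZ)-\nabla u(\bZ)\cdot(Z'-Z)\big|\le C_A\,e(I).\label{affine}
\end{gather}

Since $I$ is active, \eqref{dens} and Lemma \ref{lswept}(1) give $\omega(CI)\gtrsim m(I)$. Testing the equation $(\Delta-\partial_t)u=\omega$ against a bump function, we find a point within $C\ell$ of $I$ at which $u\ge c_0\ell$. Let $t_b:=t_I-(b\ell)^2$, where $b\ge b_0$ and $b_0$ is a large constant, and suppose that $b\ell$ is small. After time $t_b$, the function $u$ is at most the heat extension of $u(\cdot,t_b)$. By \eqref{ubound} and $u\le\Gamma(\cdot-\bY)$, we have $u(X,t_b)\lesssim b\ell+|X-x_I|$. The Gaussian tail is therefore negligible, and there is $X_b$ with
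\begin{equation}\label{early}
|X_b-x_I|\le C_b\ell,\qquad u(X_b,t_b)\ge c_0\ell/2 .
\end{equation}
By \eqref{ubound} again, $\delta(X_b,t_b)\ge c_b\ell$.

Take $b=\max(b_0,2An)$, and let $\bZ_1$ be the point $(X_b,t_b+(c_b\ell)^2/4)$. For suitable $A'$ and $c_A$, Lemma \ref{lcorr} joins $\bZ_1$ to every point of $W_A(I)$ by a path whose $c\ell$-neighborhood lies in $W_{A'}(I)$. By Harnack's inequality, $u\gtrsim\ell$ on these neighborhoods. This proves \eqref{low}. Interior estimates now give $\ell|\nabla^2u|+\ell^2|\nabla^3u|\lesssim e(I)$ along the paths. Integrating along them, and using $u_t=\Delta u$, we get \eqref{affine}.

We record one more consequence of \eqref{early}. Take $b=b_0$, choose an interior corkscrew point of $\Om_{t_b}$ near $X_b$ at a large multiple of the scale $\ell$, and apply (H). We obtain a constant $A_1\ge1$, independent of $A$, and a point
\begin{equation}\label{anchor}
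X^*\in A_1B_I\quad\text{with}\quad\delta(X^*,t)\ge\ell\ \text{ for all }t\in T_I .
\end{equation}

\smallskip
\emph{Step 4: swept cubes are rare.} Let $I$ be both $2$-good and $A$-good, and suppose that it has a swept child $I'$. By \eqref{sweep}, the point $\bZ:=(x_{I'},\,t_{I'}+2n^2\ell(I')^2)$ lies in $W_2(I)$. Hence $u(\bZ)\ge c_2'\ell$. Moving backwards in time from $\bZ$, we leave $\Om$ before we leave $2I'$, again by \eqref{sweep}. On the way we meet a point $\bZ'$ with $\delta(\bZ')=2\ell/A$. By \eqref{ubound}, $u(\bZ')\le c_2'\ell/2$ if $A$ is large. Since $Z'=Z$, \eqref{affine} gives $e(I)\gtrsim1$.

By \eqref{epack}, the active cubes of $\T$ with a swept child thus have $\sum m(I)\le C_A$. By Lemma \ref{lswept}(2), so do the swept cubes of $\T$. Hence, for every sufficiently large $A$,
\begin{equation}\label{badpack}
\sum_{I\in\T\text{ not }A\text{-good}}m(I)\le C_A .
\end{equation}

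\smallskip
\emph{Step 5: the motion is small.} Put $A_2:=4A_0+2A_1$, and fix $A\gg A_2$. For $I\in\T$ with $\ell\le c$, use Lemma \ref{lpers}(1) to choose $\bY_I\in I^*$ with $\delta(\bY_I)\gtrsim\ell$. Define
\[
L_I(X):=u(\bY_I)+\nabla u(\bY_I)\cdot(X-Y_I).
\]
For the larger cubes, put $L_I:=0$. By \eqref{ubound}, $|\nabla L_I|\lesssim1$, and $|L_I|\lesssim\ell$ on $A_2I$. Let $\epsilon(I):=e(I)$ if $I$ is $A$-good, and $\epsilon(I):=1$ otherwise. By \eqref{affine}, Lemma \ref{ltel} applies with parameter $A_2$. Integrate its conclusion against $\sigma$, and use \eqref{epack} and \eqref{badpack}. This gives
\[
\sum_{I\in\T}\big(b(I)^2+\epsilon(I)^2\big)m(I)\lesssim1,\qquad\text{where }b(I):=\ell^{-n-2}\int_{A_2I}|L_I|\,d\sigma .
\]
It therefore suffices to show that $\gamma(I^*)\lesssim b(I)$ when $I$ is $A$-good and $b(I)+e(I)$ is small.

For such $I$ we have $L_I(Y_I)\gtrsim\ell$, by \eqref{low}. Since $\sigma(A_0I)\gtrsim m(I)$, there is a point of $A_0B_I$ at which $|L_I|\lesssim b(I)\ell$. Hence $|\nabla L_I|\approx1$, and the hyperplane $\{L_I=0\}$ meets $2A_0B_I$. Let $B$ be a ball of radius $2(A_0+A_1)n\ell$ centered at a point of this intersection. Then $B_I\cup B(X^*,\ell)\subset B\subset A_2B_I$. Put $B^\pm:=B\cap\{\pm L_I>0\}$, and let $t\in T_I$.

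By \eqref{anchor}, \eqref{low} and \eqref{affine}, $L_I(X^*)>0$. Hence $|B^+\cap\Om_t|\gtrsim\ell^n$.

Next, choose a ball $B(X',3\ell)\subset B^-$. If $B(X',\ell)$ met $\Om_t$, Lemma \ref{lpers}(1) would give $\bZ\in W_A(I)$ with $Z\in B(X',2\ell)$. Then \eqref{affine} would imply $u(\bZ)\le-c\ell+Ce(I)\ell<0$, which is impossible. Hence $|B^-\setminus\Om_t|\gtrsim\ell^n$.

With these two bounds, \eqref{poin} gives
\[
|B^+\setminus\Om_t|+|B^-\cap\Om_t|\lesssim\int_{B\cap\partial\Om_t}|L_I|\,d\Hc .
\]
The set $B^+$ does not depend on $t$. Averaging over $t\in T_I$, we conclude that $\gamma(I^*)\lesssim b(I)$. This proves Claim 4, and with it Theorem \ref{tmain}.
\end{proof}

\begin{remark}
Under the conditions of Theorem \ref{tmain}, data in $L^p(\sigma)$ are attained non-tangentially $\sigma$-a.e. Indeed, \eqref{dcarl} implies that $\gamma(Q_r(\bx))\to0$ as $r\to0$, for $\sigma$-a.e.\ $\bx=(x,t)$. By Lemma \ref{lpers}(1), the complement of $\Om$ then fills a fixed proportion of $B(x,r)\times(t+r^2/2,t+r^2)$ for all small $r$. So $\bx$ is a regular point, and continuous data are attained there. The general case follows from (a) and (b) by density.
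\end{remark}

\section{Proof of Theorem \ref{tbmo}}\label{s4}

We keep the reversed time of the preceding sections, and assume that $R_0=\infty$.

\begin{proof}[Proof of necessity]
Assume \eqref{bmo}.

\smallskip
\emph{Step 1: condition} (H). Suppose that (H) fails with $M=2K$. Take $x,t,\ell$ and $f$ as in the proof of Claim 3, so that $\|f\|_*\lesssim1$ and \eqref{trapv} holds. If $|x'-x|=C_0\ell$, with $1\ll C_0\ll K$, the Gaussian bound gives $v\le c/2$ on $B(x',\ell)\times[t,t+\ell^2/4)$. By Poincar\'e's inequality on each slice, the integral of $|\nabla v|^2\ds$ over $B(x,2C_0\ell)\times[t,t+\ell^2/4)$ is $\gtrsim K\ell^{n+1}$. The segment $\{x\}\times[t,t+\ell^2]$ meets $\partial\Om$, so \eqref{bmo} bounds $K$. Thus (H) holds.

Interior estimates for $v$ at a point involve only later times. So (H) and \eqref{bmo} give, for all data $f$,
\begin{equation}\label{grad}
\ds\,|\nabla v|+\ds^2|v_t|\lesssim\|f\|_*\qquad\text{in }\Om .
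\end{equation}

\smallskip
\emph{Step 2: ampleness.} Let $((Y,0),1)$ be a station, and let $U$ be as in Lemma \ref{lpers}(3). It suffices to show that $\omega^{(Y,0)}(S)$ is small when $S\subset U\cap\partial\Om$ is compact and $\sigma(S)$ is small. By Lemma \ref{lswept}(4), we can cover $S$ by finitely many cylinders $Q_{r_i}(\bx_i)$, centered on $S$, with $\sum r_i^{n+1}$ small. Let $\mu$ have mass $r_i^{n+1}$ at $\bx_i$. Put
\[
\mathcal M(\by):=\sup_\rho\rho^{-n-1}\mu(Q_\rho(\by)),\qquad f:=\min\big(1,(1+\eps\log\mathcal M)_+\big).
\]
Then $f\in C_c(\ree)$, and $f=1$ on $S$.

The argument of Coifman and Rochberg \cite{CR} uses only \eqref{upper}. Namely, if $\lambda=\inf_{Q_\rho}\mathcal M$, then Vitali's lemma gives $\sigma(Q_\rho\cap\{\mathcal M>s\lambda\})\lesssim\rho^{n+1}/s$ for $s\ge1$. Hence $\|f\|_*\lesssim\eps$. If $\sigma(S)$ is small enough in terms of $\eps$, then $f=0$ for $t\ge3/4$, so that $v(Y,1)=0$. By \eqref{grad},
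\[
\omega^{(Y,0)}(S)\le v(Y,0)\lesssim\eps .
\]
Thus caloric measure is ample at stations, and Claim 2 gives (a).

\smallskip
\emph{Step 3: condition} (T). After translating and rescaling, suppose that $(0,0)\in\Sigma$ and $\ds(0,1)\ge4K$, with $K$ large. For $|X|\le2K$, let $\phi(X)$ be the last time $s\in[-1,1]$ with $(X,s)\notin\Om$, and put $\phi(X)=-1$ if there is none. Then $\phi$ is upper semicontinuous, and $\phi(0)\ge0$. By (H), $\phi<0$ at an interior corkscrew point of $\Om_0$ in $B(0,K)$. So $\phi$ is not constant on $B(0,K)$.

For $X_0\in B(0,K)$, maximize $\phi(y)-4K^{-2}|y-X_0|^2$ over $|y|\le2K$. If $X_0$ itself were always a maximizer, then $|\phi(y)-\phi(X_0)|\le4K^{-2}|y-X_0|^2$ on $B(0,K)$, and $\phi$ would be constant. So for some $X_0$ there is a maximizer $y\ne X_0$. It satisfies $|y-X_0|\le K/\sqrt2$ and $\phi(y)>-1$. In particular, $\by:=(y,\phi(y))\notin\Om$.

Put $e:=(y-X_0)/|y-X_0|$ and $r:=8K^{-2}|y-X_0|\le6/K$. By maximality,
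\[
\phi(X)\le\phi(y)+r\,e\cdot(X-y)+4r^2\qquad(|X-y|\le Kr).
\]
By (H), the part of $Q_{Kr}(\by)$ with $t\ge1$ lies in $\Om$. So every $(X,t)\in Q_{Kr}(\by)\setminus\Om$ has $t\le\phi(X)$. Rescale again, so that $\by=0$ and $r=1$. Then
\[
0\notin\Om,\qquad Q_K(0)\cap\{t>e\cdot X+4\}\subset\Om .
\]

Let $f:=\log_+\big(K/\max(1,\|\cdot\|)\big)$. By \eqref{upper}, $\|f\|_*\lesssim1$. Put $\bY_b:=(-be,-1)$ for $6\le b\ll K$. The exterior corkscrew at the origin gives $v(\bY_6)\ge c_0\log(K/8)$. A path from $\bY_b$ can exit $\Om$ in $Q_K(0)$ only if it reaches the set $\{t\le e\cdot X+4\}$. This happens with probability $\exp(5-b)$, so $v(\bY_b)\le\exp(5-b)\log K$.

Fix $b$ with $\exp(5-b)\le c_0/2$. By \eqref{grad}, $|v(\bY_6)-v(\bY_b)|\lesssim b$. Hence $K$ is bounded, which proves (T).
\end{proof}

\begin{proof}[Proof of sufficiency]
Assume (T) and the conditions of Theorem \ref{tmain}, and let $\|f\|_*\le1$.

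Let $\bx=(x,t)\in\Sigma$. By (H) and (T), both $\Om_{t+h}$ and its complement meet $B(x,C\sqrt h)$, for every $h>0$. This has two consequences. First, $\sigma(Q_r(\bx))\approx r^{n+1}$, so the John-Nirenberg inequality holds for $\sigma$. Second, a path starting in $\overline{Q_R(\bx)}$ leaves $\Om$ before it leaves $Q_{CR}(\bx)$ with probability at least $c$.

Given $\bY\in\Om$, put $r:=\ds(\bY)$, and let $\bx\in\Sigma$ be a nearest boundary point in the same slice. Put $Q^j:=Q_{2^jr}(\bx)$, and let $f_0$ be the $\sigma$-mean of $f$ on $Q^0$. The second consequence gives $\omega^{\bY}(Q^j)\ge1-C2^{-j\theta}$ for some $\theta>0$. The first, together with (b), gives for every $q<\infty$
\[
\int_{Q^j}|f-f_0|^q\,d\omega^{\bY}\le C_q(1+j)^q\,2^{j(n+1)/p}.
\]
Apply H\"older's inequality on each $Q^{j+1}\setminus Q^j$, with $q$ large, and sum in $j$. We get
\begin{equation}\label{var}
\int|f-f_0|^2\,d\omega^{\bY}\lesssim1 .
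\end{equation}
If $\bY=(Y,s)$, the same $f_0$ serves for all poles in $B(Y,r/4)\times[s,s+cr^2]$. So $\ds\,|\nabla v|\lesssim1$ in $\Om$, by interior estimates. If $u$ is the killed density with pole $\bY$, then It\^o's formula and \eqref{var} also give
\begin{equation}\label{ito}
\iint_\Om u\,|\nabla v|^2\lesssim1 .
\end{equation}

For a boundary cube $I$, put
\[
V(I):=2I\cap\{\ell(I)\le\ds<2\ell(I)\},\qquad a(I):=\ell(I)^{-n}\iint_{V(I)}|\nabla v|^2\lesssim1 .
\]
The sets $V(I)$ cover $\Om$ with bounded overlap. So it suffices to show that $\sum_{I\subset J_0}a(I)m(I)\lesssim m(J_0)$. By \eqref{dcarl}, we may replace $a(I)$ by $0$ whenever $\gamma(3I)$ exceeds a small constant. The remaining cubes are active, by Lemma \ref{lswept}(2). They also satisfy $\delta\ge\ell(I)/4M$ on $V(I)$, by (H) and Lemma \ref{lpers}(2).

Let $J$ be active, and take $F$, $\T$ and $u$ from the proof of Claim 4, again with $\ell(J)=1$. Each remaining cube $I$ that appears in \eqref{JNhyp} has $V(I)\subset W_A(I')$ for some $I'\in\T$ of the same side, where $A$ is a large constant. The cubes for which $I'$ is not $A$-good contribute $\lesssim1$, by \eqref{badpack}. For the others, \eqref{low} gives $a(I)m(I)\lesssim\iint_{V(I)}u|\nabla v|^2$, and these terms have sum $\lesssim1$ by \eqref{ito}. Thus \eqref{JNhyp} holds, and Lemma \ref{lJN} gives \eqref{bmo}.
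\end{proof}

\end{document}
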